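\documentclass[12pt,letterpaper]{amsart}
\usepackage{amssymb,amsthm}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\R}{\operatorname{Re}}
\newcommand{\I}{\operatorname{Im}}
\newcommand{\ep}{\epsilon}
\newcommand{\ka}{\kappa}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Id}{\mathbf{1}}
\renewcommand{\theenumi}{\alph{enumi}}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\title[Sharp well-posedness for cubic NLS on the half-line]{Sharp global well-posedness for the 1D cubic nonlinear Schr\"odinger equation on the half-line}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{35Q55}
\keywords{nonlinear Schr\"odinger equation, initial-boundary value problem, global well-posedness, Weyl function}

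\begin{document}

\begin{abstract}
We prove that the Dirichlet problem for $i\partial_tu+\partial_x^2u+\lambda u|u|^2=0$, $\lambda\in\RR$, on the half-line is globally well-posed for initial-boundary data of any size in $H^s\times H^{(2s+1)/4}$, when $-\frac12<s<\frac32$ and $s\neq\frac12$. The lower threshold is sharp.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the cubic nonlinear Schr\"odinger equation (NLS) on $\RR^+=(0,+\infty)$, forced through the boundary:
\begin{equation}\label{E:NLS}
\left\{
\begin{aligned}
&i\partial_tu+\partial_x^2u+\lambda u|u|^2=0 && \text{for }(x,t)\in\RR^+\times(0,T)\\
&u(0,t)=f(t) && \text{for }t\in(0,T)\\
&u(x,0)=\phi(x) && \text{for }x\in\RR^+.
\end{aligned}
\right.
\end{equation}
Here $\lambda\neq0$ is real and of either sign.

We write $H^s=H^s(\RR)$. For an interval $I$ and any real $s$, the space $H^s(I)$ consists of the restrictions to $I$ of elements of $H^s$, with the quotient norm. The time traces of a free wave with $H^s$ data lie locally in $H^{(2s+1)/4}$, and in no better Sobolev space \cite{KPV91}. The natural class of data is therefore
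\begin{equation}\label{E:data}
\phi\in H^s(\RR^+),\qquad f\in H^{\frac{2s+1}4}(\RR^+),\qquad \phi(0)=f(0)\ \text{ if }s>\tfrac12 .
\end{equation}
The scaling of \eqref{E:NLS} preserves $\dot H^{-1/2}\times L^2$, so the critical exponent is $s=-\frac12$.

Holmer \cite{H05} proved local well-posedness in the class \eqref{E:data} for $0\le s<\frac32$, $s\ne\frac12$. Two questions remain. The first is whether these solutions are global. The mass is not conserved, and its rate of change involves the unknown Neumann trace $\partial_xu(0,t)$. The second is what happens for $-\frac12<s<0$. We answer both, using the notion of mild solution from \cite{H05,BSZ18}. It makes sense for $s<0$, where $u|u|^2$ need not be defined.

\begin{definition}
A \emph{classical solution} on $[0,T]$ is a function $u$ in $C([0,T];H^2(\RR^+))\cap C^1([0,T];L^2(\RR^+))$ that satisfies the differential equation in \eqref{E:NLS}.
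\end{definition}

\begin{definition}
A function $u\in C([0,T];H^s(\RR^+))$ with $u(\cdot,0)=\phi$ is a \emph{mild solution} of \eqref{E:NLS}, \eqref{E:data} on $[0,T]$ if there are classical solutions $u_n$ such that $u_n\to u$ in $C([0,T];H^s(\RR^+))$ and $u_n(0,\cdot)\to f$ in $H^{\frac{2s+1}4}(0,T)$.
\end{definition}

\begin{theorem}\label{T:main}\quad
\begin{enumerate}
\item \emph{Subcritical:} Let $-\frac12<s<\frac32$, $s\ne\frac12$. For all data \eqref{E:data} and all $T>0$, problem \eqref{E:NLS} has exactly one mild solution $u$ on $[0,T]$. The map $(\phi,f)\mapsto u$ is continuous into $C([0,T];H^s(\RR^+))$.

If $s\ge0$, then $u$ is the solution constructed in \cite{H05}, which is thus global. If $s\le0$, then
\begin{equation}\label{E:uniform}
\sup_{t\ge0}\|u(t)\|_{H^s(\RR^+)}\le C\Big(s,\lambda,\|\phi\|_{H^s(\RR^+)},\|f\|_{H^{\frac{2s+1}4}(\RR^+)}\Big).
\end{equation}
\item \emph{Critical and supercritical:} Let $s\le-\frac12$ and $\delta>0$. There are a classical solution with $f=0$ and a time $t\in(0,\delta)$ such that $\|u(0)\|_{H^s(\RR^+)}<\delta$ and $\|u(t)\|_{H^s(\RR^+)}>\delta^{-1}$.
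\end{enumerate}
\end{theorem}

For $s<0$ the flow on the line is not uniformly continuous on bounded sets \cite{KPV01,CCT03}, so one cannot expect a contraction argument to work. We use instead the Weyl function $m(z,t)$ of the Zakharov--Shabat operator \cite{ZS72} with potential $u(\cdot,t)$.

The proof has two main ingredients. The first is a conservation law, \eqref{E:cons} below, with a positive density and with a current that contains no derivative of $u$. It gives a priori bounds and compactness. The second is a uniqueness theorem for the Neumann trace, Prop.~\ref{P:neumann}. The difficult values of the spectral parameter $z$ are those near the real axis, and we bypass them with the Phragm\'en--Lindel\"of principle. What remains is a scalar Riemann--Hilbert problem with a small jump.

Both ingredients depend on integrability. The results of \cite{H05} also cover $\lambda u|u|^{\alpha-1}$ with other powers $\alpha$ and with complex $\lambda$, and we prove nothing new in those cases.

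We turn to earlier work. Global classical solutions of \eqref{E:NLS} go back to Carroll and Bu \cite{CB91}. The local theory of \cite{H05} adapts the method of Colliander and Kenig \cite{CK02}. It was reproved, and extended to higher regularity, in \cite{BSZ18,ET16,FHM17}, always with $s\ge0$. Bona, Sun and Zhang \cite{BSZ18} obtained global solutions for $1\le s<\frac52$ under the stronger assumption $f\in H^{(s+1)/2}_{\rm loc}$, and Erdo\u{g}an and Tzirakis \cite{ET16} bounded the growth of solutions in that range of $s$. Recently Fan, Li and Liu \cite{FLL26} proved global existence for $0\le s<1$ when $\alpha\le2$, a range that excludes the cubic equation. To our knowledge, no local result for \eqref{E:NLS}, \eqref{E:data} was known for any $s<0$, and no large data global result for any $s<1$.

On the line, a priori bounds for $s>-\frac12$ are due to Koch and Tataru \cite{KT18} and to Killip, Vi\c{s}an and Zhang \cite{KVZ18}. Well-posedness in that range is the theorem of Harrop-Griffiths, Killip and Vi\c{s}an \cite{HKV24}. From these works we take the idea of integrating conserved quantities in the spectral parameter, and the scheme of obtaining compactness from equicontinuity and tightness. Convergence is proved in \cite{HKV24} by commuting flows. These have no evident analogue under boundary forcing, and we do not use them.

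The evolution law of the Weyl function is well known; see Sakhnovich \cite{Sa15}. It is a form of the global relation of Fokas \cite{Fo02}, which was used in \cite{BFS03,FL12} to characterize the Neumann trace for smooth data. Our use of the Phragm\'en--Lindel\"of principle is modeled on Bennewitz's proof of the Borg--Marchenko theorem \cite{Be01}. Part (b) of Theorem \ref{T:main} is a simple consequence of norm inflation on the line \cite{CCT03b,Ki19,Oh17}.

Outline: \S\ref{S:N} collects facts about function spaces. The Weyl function and the conservation law are introduced in \S\ref{S:W}. In \S\ref{S:B} we estimate the Weyl function as a function of time, and in \S\ref{S:A} we deduce the a priori bounds. Theorem \ref{T:main} is proved in \S\ref{S:E}, using two uniqueness statements whose proofs occupy \S\ref{S:U}.

\section{Notations and some function space properties}\label{S:N}

We use $\hat k(\xi)=\int e^{-ix\xi}k(x)\,dx$ and $\la\xi\ra=(1+\xi^2)^{1/2}$. Constants implied by $\lesssim$, $\sim$ and $O(\cdot)$ may depend on the Sobolev exponents. Unless otherwise stated, they do not depend on the interval or on the parameters $\Lambda$, $K$, $z$.

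For $|a|<\frac12$, multiplication by the characteristic function $\chi_I$ of an interval is bounded on $H^a$, uniformly in $I$ \cite[Lemma 3.5]{JK95}. Also, no nonzero element of $H^a$ is supported at a point. For such $a$ we identify elements of $H^a(I)$ with their extensions by zero.

For $\Lambda\ge1$ and $0<\beta<\frac12$, put $\|k\|_{H^a_\Lambda}=\|(\Lambda+|\xi|)^a\hat k\|_{L^2}$ and
$$\|h\|_{X^\beta_\Lambda}=\Lambda^{-\beta}\|h\|_{H_\Lambda^{\beta+1/2}},\qquad \|k\|_{Y^\beta_\Lambda}=\Lambda^{-\beta}\|k\|_{H_\Lambda^{\beta-1/2}}.$$
Both norms increase with $\beta$. We drop the indices when they are clear.

\begin{lemma}\label{L:XY}\quad
\begin{enumerate}
\item For $2\le a\le\infty$ and $\frac1{1-\beta}\le b\le2$,
$$\|h\|_{L^a}\lesssim\Lambda^{-1/a}\|h\|_X,\quad \|k\|_Y\lesssim\Lambda^{-1+1/b}\|k\|_{L^b},\quad \|k\|_Y\lesssim\Lambda^{-\beta}\|k\|_{H^{\beta-1/2}}.$$
\item $\|h_1h_2\|_X\lesssim\|h_1\|_{L^\infty}\|h_2\|_X+\|h_1\|_X\|h_2\|_{L^\infty}$.
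\item $\|hk\|_Y+|\int hk|\lesssim\|h\|_X\|k\|_Y$, and $\|\chi_Ik\|_Y\lesssim\|k\|_Y$.
\item If $|\R p|\sim|p|\sim\Lambda$, then $\|(\partial-p)^{-1}k\|_X\lesssim\|k\|_Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
The third inequality in (a) is immediate. The others are invariant under $h\mapsto h(\cdot/\Lambda)$, $k\mapsto\Lambda^{-1}k(\cdot/\Lambda)$, so we may take $\Lambda=1$. They are then the standard embedding and product estimates for $H^{\beta\pm1/2}$.
\end{proof}

For $I=[0,T]$, let $X(I)$ be the space of restrictions to $I$. Lemma \ref{L:XY} remains true for $h\in X(I)$ and $k$ supported in $I$. To see this for (b), compose an extension of $h$ with the radial retraction onto the disc of radius $\|h\|_{L^\infty(I)}$. The derivative of $h\in X(I)$ is regarded as an element of $Y$ supported in $I$. By density, the product rule, the chain rule and the fundamental theorem of calculus hold in $X(I)$.

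We also need the norm $\|\theta\|_Z=\|\theta\|_{L^\infty(I)}+\|\theta'\|_Y$.

\begin{lemma}\label{L:Z}
We have $\|\theta h\|_{X(I)}\lesssim\|\theta\|_Z\|h\|_{X(I)}$, and $\|\theta k\|_Y\lesssim\|\theta\|_Z\|k\|_Y$ for $k$ supported in $I$. If $\|\theta\|_Z\lesssim1$, then $\|e^\theta-1\|_Z\lesssim\|\theta\|_Z$.
\end{lemma}

\begin{proof}
Extend $\theta$ by constants on both sides of $I$. Let $\theta_2=(\partial+\Lambda)^{-1}\theta'$ and $\theta_1=\theta-\theta_2$. Then $\theta_1'=\Lambda\theta_2$, so
$$\|\theta_2\|_X+\|\theta_1\|_{L^\infty}+\Lambda^{-1}\|\theta_1'\|_{L^\infty}\lesssim\|\theta\|_Z.$$
Bounded Lipschitz functions are multipliers of $H^a$ for $|a|\le1$. After rescaling, this gives the first two claims. They make $Z$ a Banach algebra, which gives the third.
\end{proof}

\begin{lemma}\label{L:ODE}
Suppose $h\in X(I)$ satisfies $h'=ph+k$ on $I=[0,T]$, where $|p|\le\Lambda$. Then
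$$\|h\|_{X(I)}\lesssim|h(0)|+\|k\|_Y+\Lambda^{1/2}\|h\|_{L^2(I)}.$$
The last term may be omitted if $\R p\le-\Lambda/4$.
\end{lemma}

\begin{proof}
On $I$ we have $h=h(0)e^{-\Lambda|t|}+(\partial+\Lambda)^{-1}(k+(p+\Lambda)\chi_Ih)$. If $\R p<0$, we also have $h=h(0)e^{p|t|}+(\partial-p)^{-1}k$.
\end{proof}

We shall often use the elementary fact that, for $0<\beta<\frac12$ and $K\ge1$,
\begin{equation}\label{E:elem}
\int_K^\infty\frac{\Lambda^{2\beta}\,d\Lambda}{(\Lambda+|\xi|)^2}\sim(K+|\xi|)^{2\beta-1}.
\end{equation}

\begin{lemma}\label{L:square}\quad
\begin{enumerate}
\item Let $0<\beta<\frac12$, and fix $\omega$ with $|\omega|=1$ and $\R\omega>0$. If $k\in H^{\beta-1/2}$ is supported in $[0,\infty)$ and $K\ge1$, then
$$\|k\|_{H_K^{\beta-1/2}}^2\sim\int_K^\infty\Lambda^{2\beta}\|(\partial-\Lambda\omega)^{-1}k\|_{L^2(\RR^+)}^2\,d\Lambda .$$
\item If $0<\beta<1$, then
$$\int_1^\infty\Lambda^{2\beta-1}\|(\Lambda+|\xi|)^{-1}\hat k\|_{L^1}^2\,d\Lambda\lesssim\|k\|_{H^{\beta-1/2}}^2 .$$
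\end{enumerate}
\end{lemma}

\begin{proof}
In (a), the bound for the integral follows from \eqref{E:elem}. Conversely, let $h=(\partial-\Lambda\omega)^{-1}k$. Denote by the subscripts $e$ and $o$ the even and odd extensions from $\RR^+$. Then $k_o=h_e'-\Lambda\omega h_o$ on $\RR$, so $\|k_o\|_{H^{-1}_\Lambda}\lesssim\|h\|_{L^2(\RR^+)}$. Now apply \eqref{E:elem}, and Lemma \ref{L:XY}(c) to $k=\chi_{\RR^+}k_o$.

Part (b) is Schur's test for the kernel $\Lambda^\beta y^{1-\beta}/(\Lambda+y)$ on $L^2(dy/y)$, with $y=1+|\xi|$.
\end{proof}

\section{The Weyl function}\label{S:W}

After multiplying $u$ by a constant, we may assume that $\lambda=-2\sigma$ with $\sigma=\pm1$. Except where another value of $s$ is specified, we assume from now on that
$$-\tfrac12<s<0,\qquad \ep=\tfrac{2s+1}4\in(0,\tfrac14),\qquad\text{so that } s=2\ep-\tfrac12 .$$
For $z\in\mathbb C$ we write $\ka=|z|$ and $p=-iz^2$. The NLS equation is equivalent to the identity $\partial_tB^x-\partial_xB^t+[B^x,B^t]=0$ for the Lax pair \cite{ZS72}
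\begin{equation}\label{E:lax}
B^x=\begin{bmatrix}-\frac{iz}2&u\\ \sigma\bar u&\frac{iz}2\end{bmatrix},\qquad
B^t=\begin{bmatrix}\frac p2-i\sigma|u|^2&zu+iu_x\\ \sigma(z\bar u-i\bar u_x)&-\frac p2+i\sigma|u|^2\end{bmatrix}.
\end{equation}
We work in the region
$$\Sigma=\{z:\ |z|\ge1,\ \tfrac\pi8\le\arg z\le\tfrac{7\pi}8\}.$$
For functions of $x$, the spaces $X$ and $Y$ are always $X_\ka^{2\ep}$ and $Y_\ka^{2\ep}$. Thus $\|u\|_Y\lesssim\ka^{-2\ep}\|u\|_{H^s}$.

\begin{lemma}\label{L:r}
There is $\eta_0>0$ with the following property. If $u\in H^s(\RR^+)$, $\|u\|_{H^s}\le\eta_0$ and $z\in\Sigma$, then
\begin{equation}\label{E:rx}
r_x=-izr+u-\sigma\bar ur^2
\end{equation}
has a unique small solution $r\in X$. With $r^0=(\partial_x+iz)^{-1}u$, it satisfies $|r|\le\frac12$ and
\begin{equation}\label{E:rbound}
\|r\|_X\lesssim\ka^{-2\ep}\|u\|_{H^s},\qquad \|r-r^0\|_X\lesssim\ka^{-6\ep}\|u\|_{H^s}^3 .
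\end{equation}
It depends smoothly on $u$, and it is holomorphic in $z$, with the same bounds, in a neighborhood of $\Sigma$.
\end{lemma}

\begin{proof}
By Lemma \ref{L:XY}, the map $r\mapsto(\partial_x+iz)^{-1}(u-\sigma\bar ur^2)$ is a contraction on a small ball of $X$. The same is true in a slightly larger region of $z$.
\end{proof}

The \emph{Weyl function} of $u$ is $m(z)=r|_{x=0}$. The following version of the Borg--Marchenko theorem is proved in \S\ref{S:U}.

\begin{proposition}\label{P:BM}
If $\eta_0$ is small enough, then two potentials in the ball $\|u\|_{H^s}\le\eta_0$ with the same Weyl function on $\Sigma$ are equal.
\end{proposition}

\begin{lemma}\label{L:cons}
Let $u$ be a classical solution with $\|u(t)\|_{H^s}\le\eta_0$ for all $t$, and let $z\in\Sigma$. Then for $x\ge0$,
\begin{equation}\label{E:rt}
r_t=pr+zu+iu_x-2i\sigma|u|^2r-\sigma(z\bar u-i\bar u_x)r^2,
\end{equation}
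and
\begin{equation}\label{E:cons}
\rho_t=J_x,\qquad\text{where}\quad \rho=\frac{|r|^2}{1-\sigma|r|^2},\quad J=2\,\frac{(\R z)|r|^2+\I(\bar ur)}{1-\sigma|r|^2}.
\end{equation}
\end{lemma}

\begin{proof}
Since $u\in C^1_tL^2_x$, we have $r\in C^1_tX$, and then $r\in C^1_tH^1_x$ by \eqref{E:rx}. Let $W\in L^2(\RR^+)$ be the difference of the two sides of \eqref{E:rt}. The compatibility of \eqref{E:lax} gives $W_x=-(iz+2\sigma\bar ur)W$. Since $\I z>0$ and $u\to0$ as $x\to\infty$, $|W|$ is nondecreasing for large $x$. Hence $W=0$.

Put $q=z\bar u-i\bar u_x$ and $\ell=-\frac\sigma2\log(1-\sigma|r|^2)$. Note that $\R p=2\R z\I z$ and $\overline{zu+iu_x}=q-2i(\I z)\bar u$. Direct computation from \eqref{E:rx}, \eqref{E:rt} and the equation for $u$ gives
$$\ell_x=\R(\bar ur)+(\I z)\rho,\qquad \ell_t=\R(qr)+(\I z)J,\qquad (\bar ur)_t=(i|u|^2+qr)_x .$$
Now \eqref{E:cons} follows from $\ell_{xt}=\ell_{tx}$.
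\end{proof}

We set $N(z,t)=\int_0^\infty\rho\,dx$, so that $N\sim\|r\|_{L^2(\RR^+)}^2$.

\section{Estimates for the Weyl function in time}\label{S:B}

Let $u$ be a classical solution on an interval $I=[0,T]$ of any length. Put
$$f=u(0,\cdot),\qquad g=u_x(0,\cdot),\qquad F=\chi_If,\qquad G=\chi_Ig,$$
and
$$M=M(T)=\sup_{0\le t\le T}\Big(\|u(t)\|_{H^s}+\|\chi_{[0,t]}f\|_{H^\ep}+\|\chi_{[0,t]}g\|_{H^{\ep-1/2}}\Big).$$
Throughout this section $M$ is assumed to be smaller than a constant depending only on $s$. For functions of $t$, the spaces $X$ and $Y$ are $X^\ep_{\ka^2}$ and $Y^\ep_{\ka^2}$.

Let $m(z,t)$ be the Weyl function of $u(t)$. Then $|m|\lesssim\ka^{-2\ep}M$ by \eqref{E:rbound}. By \eqref{E:rt}, on $I$ we have
\begin{equation}\label{E:m}
m_t=pm+zF+iG+\cN,\qquad \cN=-2i\sigma|F|^2m-\sigma(z\bar F-i\bar G)m^2 .
\end{equation}
Lemma \ref{L:XY}(a) and the embedding $H^\ep\subset L^{2/(1-2\ep)}$ give
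\begin{equation}\label{E:coef}
\begin{gathered}
\|zFh\|_Y\lesssim M\|h\|_{L^\infty},\qquad \||F|^2h\|_Y\lesssim\ka^{-4\ep}M^2\|h\|_{L^\infty},\\
\|G\|_Y\lesssim\ka^{-2\ep}M.
\end{gathered}
\end{equation}

\begin{lemma}\label{L:m}
For $z\in\Sigma$ we have $\|m\|_{X(I)}\lesssim M+\ka\|m\|_{L^2(I)}$. If also $|\R z|\ge\ka/2$, then
$$\|m\|_{X(I)}\lesssim M,\qquad \|\cN\|_Y\lesssim\ka^{-4\ep}M^3 .$$
\end{lemma}

\begin{proof}
By \eqref{E:coef} and Lemma \ref{L:XY}, $\|\cN\|_Y\lesssim\ka^{-4\ep}M^2(M+\|m\|_{X(I)})$. The first claim follows from Lemma \ref{L:ODE}, since $M$ is small. Integrating \eqref{E:cons} gives
\begin{equation}\label{E:flux}
N(z,T)-N(z,0)=-2\int_I\frac{(\R z)|m|^2+\I(\bar fm)}{1-\sigma|m|^2}\,dt .
\end{equation}
Since $0\le N\lesssim\ka^{-1}M^2$, we obtain $|\R z|\,\|m\|_{L^2(I)}^2\lesssim\ka^{-1}M^2+M\|m\|_{L^2(I)}$. If $|\R z|\ge\ka/2$, this yields $\ka\|m\|_{L^2(I)}\lesssim M$.
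\end{proof}

Two rays play a special role:
$$z_+=\ka e^{i\pi/4},\qquad z_-=\ka e^{3i\pi/4},\qquad\text{on which } p=\pm\ka^2 .$$
For $z=z_\pm$, equation \eqref{E:m} gives $\chi_Im=m^0_\pm+R_\pm$, where
\begin{equation}\label{E:R}
\begin{aligned}
m^0_\pm&=z(\partial_t-p)^{-1}F,\\
R_\pm&=(\partial_t-p)^{-1}\big(iG+\cN+m(z,0)\delta_0-m(z,T)\delta_T\big).
\end{aligned}
\end{equation}
By Lemma \ref{L:m},
\begin{equation}\label{E:Rbound}
\|R_\pm\|_{L^a}\lesssim\ka^{-2/a-2\ep}M\qquad(2\le a\le\infty).
\end{equation}
Put $\cB=\sum_\pm(|m(z_\pm,0)|+|m(z_\pm,T)|)$. Then \eqref{E:R} also shows that
\begin{equation}\label{E:GR}
\ka\|G\|_{H^{-1}_{\ka^2}}\lesssim\ka\|R_+\|_{L^2}+\cB+\ka^{-4\ep}M^3 .
\end{equation}
Finally, define $w$ and $Q$ by
$$\hat w(\tau)=\frac{\ka^2-\tau}{\ka^4+\tau^2}\hat F(\tau),\qquad Q=\frac{\sqrt2\,\ka}{2\pi}\int\frac{\tau|\hat F(\tau)|^2}{\ka^4+\tau^2}\,d\tau .$$

\begin{lemma}\label{L:identity}
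For $\ka\ge1$ and either choice of sign,
\begin{multline}\label{E:identity}
N(z_\pm,T)-N(z_\pm,0)\pm\sqrt2\,\ka\|R_\pm\|_{L^2}^2\\
=\pm Q-2\R\int iG\bar w\,dt+O\big(\cB\|w\|_{L^\infty}+\ka^{-1-6\ep}M^4\big).
\end{multline}
\end{lemma}

\begin{proof}
The Fourier transforms of $m^0_\pm$ and $\ka w$ are $O(\ka|\hat F|/(\ka^2+|\tau|))$. The Hausdorff--Young and H\"older inequalities, together with \eqref{E:Rbound}, give
$$\|m\|_{L^a(I)}+\|\ka w\|_{L^a}\lesssim\ka^{-2/a-2\ep}M\quad(a=6,\infty),\qquad \|\ka w\|_X\lesssim M .$$
Replacing the denominator in \eqref{E:flux} by $1$ therefore causes an error
$$\lesssim(\ka\|m\|_{L^2(I)}+\|F\|_{L^2})\|m\|_{L^6(I)}^3\lesssim\ka^{-1-6\ep}M^4 .$$

Write $(a,b)=\int a\bar b\,dt$. What remains on the right of \eqref{E:flux} is
\begin{multline*}
-2\R z\,\|R_\pm\|_{L^2}^2-\Big[2\R z\,\|m^0_\pm\|_{L^2}^2+2\I(m^0_\pm,F)\Big]\\
-2\R\big(R_\pm,\,2(\R z)m^0_\pm+iF\big).
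\end{multline*}
Here $2\R z=\pm\sqrt2\ka$. Since
$$\I\frac{z}{i\tau-p}=\mp\frac{\ka}{\sqrt2}\,\frac{\ka^2+\tau}{\ka^4+\tau^2},$$
the square bracket equals $\mp Q$. Since $2z\R z=ip+\ka^2$, the Fourier transform of $2(\R z)m^0_\pm+iF$ is $(\ka^2-\tau)\hat F/(i\tau-p)$. So, for both signs, the last inner product equals
$$\big(iG+\cN+m(z,0)\delta_0-m(z,T)\delta_T,\ w\big).$$
The two Dirac masses contribute $O(\cB\|w\|_{L^\infty})$. Lastly,
\begin{align*}
\ka|(\cN,w)|&\lesssim\||F|^2m\|_Y\|\ka w\|_X+\ka\|F\|_{L^2}\|m\|_{L^6(I)}^2\|\ka w\|_{L^6}\\
&\qquad+\|G\|_Y\|m^2\ka\bar w\|_{X(I)}\\
&\lesssim\ka^{-6\ep}M^4 .\qedhere
\end{align*}
\end{proof}

The next result says that $F$ and $m(\cdot,0)$ determine $G$. It is stated for general solutions of \eqref{E:m}, because we shall apply it to limits of classical solutions. It is proved in \S\ref{S:U}.

\begin{proposition}\label{P:neumann}
There is $\eta>0$, depending only on $s$, with the following property. Let $T\le\eta$. Let $F$, $G_1$, $G_2$ be supported in $I$, with $\|F\|_{H^\ep}\le\eta$ and $\|G_j\|_{H^{\ep-1/2}}\le\eta$. For $j=1,2$, let $m_j$ be continuous on $\Sigma\times I$ and holomorphic in $z$ in the interior of $\Sigma$, with $|m_j|\le\eta$. Assume that
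\begin{enumerate}
\item for each $z\in\Sigma$, $m_j(z,\cdot)\in X(I)$ solves \eqref{E:m} with $G=G_j$;
\item $\|m_j(z,\cdot)\|_{X(I)}\le\eta$ if $|\R z|\ge\ka/2$ or $\ka\le2$;
\item $\|m_1(z_\pm,\cdot)-m_2(z_\pm,\cdot)\|_{L^2(I)}\le\ka^{-1-2\ep}$;
\item $m_1(\cdot,0)=m_2(\cdot,0)$.
\end{enumerate}
Then $G_1=G_2$ and $m_1=m_2$.
\end{proposition}

\section{Estimates for classical solutions}\label{S:A}

We keep the notation of \S\ref{S:B} and write $\phi=u(\cdot,0)$. For $K\ge1$, let
$$\omega_K(F)^2=\int\la\tau\ra^{2\ep}\Big(\frac{\la\tau\ra}{K^2+|\tau|}\Big)^{1-4\ep}|\hat F|^2\,d\tau+\int_K^\infty\ka^{4\ep+1}\Big\|\frac{\hat F}{\ka^2+|\tau|}\Big\|_{L^1}^2d\ka .$$
Lemma \ref{L:square}(b), with $\beta=\ep+\frac12$ and $\Lambda=\ka^2$, shows that $\omega_K(F)\lesssim\|F\|_{H^\ep}$. The seminorms $\omega_K$ tend to zero pointwise as $K\to\infty$. Hence they tend to zero uniformly on compact subsets of $H^\ep$.

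\begin{proposition}\label{P:small}
There is $\eta_1>0$, independent of $T$, such that every classical solution with $\|\phi\|_{H^s}+\|F\|_{H^\ep}\le\eta_1$ satisfies
\begin{equation}\label{E:small}
M\lesssim\|\phi\|_{H^s}+\|F\|_{H^\ep},
\end{equation}
and, for all $K\ge1$,
\begin{equation}\label{E:tail}
\|u(T)\|_{H^s_K}^2\lesssim\|\phi\|_{H^s_K}^2+M\omega_K(F)+K^{-2\ep}M^4 .
\end{equation}
\end{proposition}

\begin{proof}
Assume first that $M$ is small. Take the upper sign in \eqref{E:identity}, multiply by $\ka^{4\ep}$, and integrate over $\ka\ge K$.

By \eqref{E:rbound}, $\|r-r^0\|_{L^2}\lesssim\ka^{-1/2-6\ep}M^3$. So Lemma \ref{L:square}(a) shows that $\int_K^\infty\ka^{4\ep}N(z_+,t)\,d\ka$ is comparable to $\|u(t)\|_{H^s_K}^2$, up to an error $O(K^{-8\ep}M^6)$.

By \eqref{E:elem},
$$\int_K^\infty\ka^{4\ep}|Q|\,d\ka\lesssim\int|\tau|(K^2+|\tau|)^{2\ep-1}|\hat F|^2\,d\tau\lesssim\omega_K(F)^2 .$$
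Since $4\ep<1$,
$$\int_K^\infty\ka^{4\ep}|(G,w)|\,d\ka\lesssim\int(K^2+|\tau|)^{2\ep-\frac12}|\hat F||\hat G|\,d\tau\lesssim M\omega_K(F).$$
Next, $|m|\lesssim\|(\ka+|\xi|)^{-1}\hat u\|_{L^1}+\ka^{-6\ep}M^3$ by \eqref{E:rbound}. So Lemma \ref{L:square}(b) gives
\begin{equation}\label{E:B}
\int_1^\infty\ka^{4\ep-1}\cB^2\,d\ka\lesssim\|\phi\|_{H^s}^2+\|u(T)\|_{H^s}^2+M^6 .
\end{equation}
By Cauchy--Schwarz, $\int_K^\infty\ka^{4\ep}\cB\|w\|_{L^\infty}\,d\ka\lesssim M\omega_K(F)$. Altogether,
$$\|u(T)\|_{H^s_K}^2+\int_K^\infty\ka^{4\ep+1}\|R_+\|_{L^2}^2\,d\ka\lesssim\|\phi\|_{H^s_K}^2+M\omega_K(F)+K^{-2\ep}M^4,$$
which contains \eqref{E:tail}.

Now take $K=1$. Square \eqref{E:GR}, multiply by $\ka^{4\ep-1}$, and integrate. With \eqref{E:elem} and \eqref{E:B}, this gives
$$\|u(T)\|_{H^s}^2+\|G\|_{H^{\ep-1/2}}^2\lesssim\|\phi\|_{H^s}^2+M\|F\|_{H^\ep}+M^4 .$$
The same holds on each $[0,t]\subset I$, and $\|\chi_{[0,t]}F\|_{H^\ep}\lesssim\|F\|_{H^\ep}$. Hence \eqref{E:small} holds as long as $M$ is small. For a classical solution, $t\mapsto M(t)$ is continuous and $M(0)=\|\phi\|_{H^s}$. A continuity argument removes the smallness assumption on $M$.
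\end{proof}

To treat large data we use the rescaled solutions $u^\nu(x,t)=\nu^{-1}u(x/\nu,t/\nu^2)$, $\nu\ge1$. Their data satisfy
\begin{equation}\label{E:scale}
\begin{gathered}
\nu^{-1/2}\|\phi\|_{H^s}\le\|\phi^\nu\|_{H^s}\le\nu^{-2\ep}\|\phi\|_{H^s},\\
\|F^\nu\|_{H^\ep}\lesssim\|F\|_{L^2}+\nu^{-2\ep}\|F\|_{H^\ep}.
\end{gathered}
\end{equation}

\begin{proposition}\label{P:large}
Let $-\frac12<s\le0$. If $u$ is a classical solution on $[0,T]$ and $\|\phi\|_{H^s}+\|f\|_{H^{(2s+1)/4}(0,T)}\le A$, then $\sup_t\|u(t)\|_{H^s}\le C(s,A)$.
\end{proposition}

\begin{proof}
Let $s<0$. Divide $[0,T]$ into $O(1+A^2)$ intervals, on each of which the $L^2$ norm of $f$ is at most a small multiple of $\eta_1$. Consider one of them, with left endpoint $t_0$. By \eqref{E:scale}, Prop.~\ref{P:small} applies on it after a rescaling with $\nu^{2\ep}\sim1+A+\|u(t_0)\|_{H^s}$. Thus $\|u(t)\|_{H^s}\lesssim\nu^{1/2}$ there. Induction over the intervals proves the claim.

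For $s=0$, we apply the above at the regularity $-\frac1{10}$, that is, with $\ep=\frac15$. The number of intervals and the factors $\nu$ are bounded in terms of $A$. It therefore suffices to prove
\begin{equation}\label{E:L2}
\|u(T)\|_{L^2}\lesssim1+\|\phi\|_{L^2}+\|F\|_{H^{1/4}}
\end{equation}
when the quantity $M$, defined with $\ep=\frac15$, is small.

Subtract the two identities \eqref{E:identity}. The term containing $G$ cancels, leaving
\begin{equation}\label{E:diff}
\ka^2\|R_+\|_{L^2}^2\lesssim\sum_{t\in\{0,T\}}\ka|N(z_+,t)-N(z_-,t)|+\ka|Q|+\ka\cB\|w\|_{L^\infty}+\ka^{-6/5}.
\end{equation}
For $x<0$ we have $r^0(x)=e^{-izx}r^0(0)$. Hence \eqref{E:rbound} and Plancherel's theorem give
$$N(z_\pm,t)=\frac1{2\pi}\int\frac{|\hat u(\xi,t)|^2\,d\xi}{\xi^2\pm\sqrt2\ka\xi+\ka^2}-\frac{|r^0(0)|^2}{\sqrt2\,\ka}+O(\ka^{-1-8/5}).$$
The two kernels differ in absolute value by $2\sqrt2\ka|\xi|/(\xi^4+\ka^4)$, and $\int_0^\infty\ka^2|\xi|(\xi^4+\ka^4)^{-1}d\ka$ does not depend on $\xi\neq0$.

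Let $S=1+\|\phi\|_{L^2}+\|u(T)\|_{L^2}$. Lemma \ref{L:square}(b) with $\beta=\frac12$ bounds $\int_1^\infty|r^0(0)|^2d\ka$ (at $t=0,T$) and $\int_1^\infty\cB^2d\ka$ by $O(S^2)$. With $\beta=\frac34$, it gives $\int_1^\infty\ka^2\|w\|_{L^\infty}^2d\ka\lesssim\|F\|_{H^{1/4}}^2$. Also $\int_1^\infty\ka|Q|\,d\ka\lesssim\|F\|_{H^{1/4}}^2$.

We now integrate \eqref{E:diff} over $\ka\ge1$, and use \eqref{E:GR} and \eqref{E:elem}. The result is
$$\|G\|_{H^{-1/4}}\lesssim S+\|F\|_{H^{1/4}}.$$
Inserting this in the mass identity $\|u(T)\|_{L^2}^2=\|\phi\|_{L^2}^2+2\I\int\bar FG\,dt$ yields \eqref{E:L2}.
\end{proof}

\section{Existence: Proof of Theorem \ref{T:main}}\label{S:E}

\subsection{The case $-\frac12<s<0$}

\begin{proposition}\label{P:conv}
Let $u_n$ be classical solutions on $[0,T]$ whose data $(\phi_n,f_n)$ converge to $(\phi,f)$ in $H^s(\RR^+)\times H^\ep(0,T)$. Then $u_n$ converges in $C([0,T];H^s(\RR^+))$.
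\end{proposition}

\begin{proof}
By Prop.~\ref{P:large}, the norms $\|u_n(t)\|_{H^s}$ are uniformly bounded. Partition $[0,T]$ so that $f$ is small in $L^2$ on each piece. Rescale by one large factor $\nu$, and then subdivide into short intervals. By \eqref{E:scale} and induction over the intervals, we may assume that $T$ and $\|\phi_n\|_{H^s}+\|F_n\|_{H^\ep}$ are as small as we like. By \eqref{E:small}, the quantities $M$ are then also small.

\emph{Step 1. The set $\{u_n(t):n\ge1,\ t\in I\}$ is precompact in $H^s$.}
The map $(t,f)\mapsto\chi_{[0,t]}f$ is continuous into $H^\ep$, so the functions $\chi_{[0,t]}f_n$ form a precompact set. By \eqref{E:tail},
\begin{equation}\label{E:equi}
\lim_{K\to\infty}\sup_{n,t}\|u_n(t)\|_{H^s_K}=0 .
\end{equation}

Next take $z=i$. Let $\psi$ be smooth and real, with $\psi=0$ for $x\le1$ and $\psi=1$ for $x\ge2$. Put $\psi_L=\psi(\cdot/L)$, $L\ge1$. By \eqref{E:cons} and Lemma \ref{L:XY}(c),
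$$\Big|\frac d{dt}\int\psi_L^2\rho_n\,dx\Big|\lesssim\|u_n\|_Y\Big\|\frac{(\psi_L^2)'\,r_n}{1-\sigma|r_n|^2}\Big\|_X\lesssim\frac1L .$$
At $t=0$ the functions $r_n$ converge in $L^2$. Hence $\psi_Lr_n(t)\to0$ in $L^2$ as $L\to\infty$, uniformly in $n$ and $t$. These functions are bounded in $H^{1/2+2\ep}$, so they also tend to zero in $H^{1/2+\ep}$. By \eqref{E:rx},
$$\psi_Lu_n=\psi_L(\partial_xr_n-r_n)+\sigma\bar u_nr_n\cdot\psi_Lr_n .$$
Therefore $\psi_Lu_n(t)\to0$ in $H^{-1}$, uniformly. By Rellich's theorem our set is precompact in $H^{-1}$. By \eqref{E:equi} it is precompact in $H^s$.

\emph{Step 2. The Weyl functions $m_n$ converge locally uniformly on $\Sigma\times I$.}
They are uniformly bounded and holomorphic near $\Sigma$. By Lemma \ref{L:m}, they are bounded in $H^{1/2+\ep}(I)$, locally uniformly in $z$. So every subsequence has a further subsequence along which $m_n\to m$ locally uniformly and $G_n\rightharpoonup G$ in $H^{\ep-1/2}$.

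Since $I$ is bounded, $m_n(z,\cdot)\to m(z,\cdot)$ in $H^{\beta+1/2}(I)$ and $G_n\to G$ in $H^{\beta-1/2}$ for $0<\beta<\ep$. Also $F_n\to F$ in $H^\ep$. We may thus pass to the limit in \eqref{E:m}.

Any two such limits satisfy the hypotheses of Prop.~\ref{P:neumann}. Indeed, (b) follows from Lemma \ref{L:m}, and (c) from \eqref{E:Rbound}, because $m^0_\pm$ depends only on $F$. For (d), note that $m(\cdot,0)$ is the Weyl function of $\phi$. So the limit is unique, and the whole sequence converges.

\emph{Step 3.} Suppose $u_n$ is not Cauchy in $C(I;H^s)$. Then there are $n_k,n_k'\to\infty$ and $t_k\in I$ with $\|u_{n_k}(t_k)-u_{n_k'}(t_k)\|_{H^s}\ge c>0$. By Step 1 we may assume that these two sequences converge in $H^s$, necessarily to different limits. By Step 2 the limits have the same Weyl function. This contradicts Prop.~\ref{P:BM}.
\end{proof}

For $\phi\in H^2(\RR^+)$ and $f\in C^2$ with $\phi(0)=f(0)$, problem \eqref{E:NLS} has a global classical solution for either sign of $\lambda$ \cite{CB91}; see also \cite{BSZ18}. Pairs of functions in $C_c^\infty(\RR^+)$ are dense in $H^s(\RR^+)\times H^\ep(\RR^+)$. So Prop.~\ref{P:conv} produces a mild solution on every $[0,T]$, and Prop.~\ref{P:large} gives \eqref{E:uniform}.

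Uniqueness follows by applying Prop.~\ref{P:conv} to two approximating sequences, interlaced. For continuity, let $(\phi_k,f_k)\to(\phi,f)$, with mild solutions $u_k$ and $u$. Choose a classical solution $v_k$ within $1/k$ of $u_k$, with boundary value within $1/k$ of $f_k$. Then $v_k\to u$ by Prop.~\ref{P:conv} and uniqueness. Hence $u_k\to u$.

\subsection{The case $s\ge0$}

A mild solution at regularity $s\ge0$ is also one at regularity $-\frac14$, so it is unique.

We use the local theory of \cite[Theorem 1.5 and \S7]{H05}; see also \cite{BSZ18}. For $0\le s<\frac32$, $s\neq\frac12$, it provides a solution on a maximal interval $[0,T^*)$. On compact subintervals this solution is mild, is a distributional solution with strong traces, and depends continuously on the data. If $T^*<\infty$, then $\|u(t)\|_{H^s(\RR^+)}\to\infty$ as $t\uparrow T^*$. We need only show that $T^*=\infty$.

For $s=0$, this and \eqref{E:uniform} follow from Prop.~\ref{P:large}. The $L^2$ solution moreover belongs to $L^4_tL^\infty_x$ on bounded time intervals. This follows from the integral equation in \cite[\S7]{H05}, the Strichartz estimates, and the $L^4_tL^\infty_x$ bound for the boundary forcing operator in the proof of \cite[Lemma 6.3]{H05}.

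Now let $s>0$. We first record a linear estimate. Suppose $iv_t+v_{xx}=k$ on $\RR^+\times(0,1)$, with data $(\phi,f)$ as in \eqref{E:data}. Then
\begin{equation}\label{E:lin}
\|v\|_{L^\infty_tH^s(\RR^+)}\lesssim\|\phi\|_{H^s(\RR^+)}+\|f\|_{H^{\frac{2s+1}4}(\RR^+)}+\|k\|_{L^2_tH^s(\RR^+)} .
\end{equation}
To see this, extend $k$ to $x\in\RR$ and let $\mathcal Dk=-i\int_0^te^{i(t-t')\partial_x^2}k(t')\,dt'$. By \cite[Lemmas 2.2, 2.3, 4.1, 6.3]{H05} and the linear uniqueness result of \cite[\S8]{H05}, it is enough to check that
$$\|\mathcal Dk(0,\cdot)\|_{H^{(2s+1)/4}(0,2)}\lesssim\|k\|_{L^2_tH^s}.$$
For $s=-\frac12$, this is local smoothing \cite{KPV91} combined with Minkowski's inequality. For $s=\frac32$, it follows from that case and the identity $\partial_t\mathcal Dk=-ik+i\mathcal D\partial_x^2k$. Interpolation gives the intermediate values of $s$.

Suppose $T^*<\infty$. By uniqueness, $u$ agrees with the global $L^2$ solution, so $u\in L^4([0,T^*];L^\infty(\RR^+))$. For $t_0<t_1<T^*$ with $T^*-t_0\le1$, apply \eqref{E:lin} from time $t_0$ with $k=2\sigma\chi_{[t_0,t_1]}u|u|^2$. Since $\|u|u|^2\|_{H^s(\RR^+)}\lesssim\|u\|_{L^\infty(\RR^+)}^2\|u\|_{H^s(\RR^+)}$, we get
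$$\sup_{[t_0,t_1]}\|u\|_{H^s(\RR^+)}\le C(t_0)+C\|u\|_{L^4([t_0,T^*];L^\infty)}^2\sup_{[t_0,t_1]}\|u\|_{H^s(\RR^+)} .$$
For $t_0$ close to $T^*$ the last term can be absorbed. Then $\|u(t)\|_{H^s(\RR^+)}$ stays bounded as $t\uparrow T^*$, a contradiction. This proves part (a).

\subsection{The case $s\le-\frac12$}

On the line, there are a Schwartz solution $U$ and a time $t\in(0,\delta)$ with $\|U(0)\|_{H^s}<\delta/2$ and $\|U(t)\|_{H^s}>\delta^{-1}$. See \cite{CCT03b,Ki19,Oh17}, or \cite[Appendix A]{HKV24}.

Let $V_L(x,t')=U(x-L,t')-U(-x-L,t')$, and let $u_L$ be the solution on the line with data $V_L(\cdot,0)$. It is odd, so it restricts to a classical solution on $\RR^+$ with $f=0$. Moreover $\|u_L(0)\|_{H^s(\RR^+)}<\delta$.

As $L\to\infty$, the function $V_L$ solves the equation up to an error that tends to zero in $L^\infty([0,\delta];L^2)$. Both $u_L$ and $V_L$ are bounded uniformly in $L$, by conservation of mass and energy. Gronwall's inequality gives $\|u_L(t)-V_L(t)\|_{L^2}\to0$. Pairing with translates of test functions, we obtain
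$$\liminf_{L\to\infty}\|u_L(t)\|_{H^s(\RR^+)}\ge\|U(t)\|_{H^s}>\delta^{-1}.$$
This proves part (b).

\section{Uniqueness: Proof of Props.\ \ref{P:BM} and \ref{P:neumann}}\label{S:U}

Both proofs compare the fundamental matrices of two linear systems on an interval $I=[0,T]$.

Let $B=B'+B''$ be a traceless $2\times2$ matrix supported in $I$. Suppose that $\Lambda^{-1}\|B'\|_{L^\infty}$ and $\|B''\|_{Y_\Lambda}$ are small. Then $\partial\Phi=B\Phi$, $\Phi(0)=\Id$, has a unique solution in $X_\Lambda(I)$, and
\begin{equation}\label{E:Phi}
\|e^{-\Lambda t}\Phi\|_{X_\Lambda(I)}\lesssim1,\qquad\det\Phi=1 .
\end{equation}
Indeed, $\Psi=e^{-\Lambda t}\Phi$ solves $\Psi=e^{-\Lambda|t|}\Id+(\partial+\Lambda)^{-1}(B\Psi)$, and this is a contraction by Lemma \ref{L:XY}. The solution depends holomorphically on $B$.

\begin{lemma}\label{L:P}
For $j=1,2$, let $B_j=\left[\begin{smallmatrix}-a_j&b_j\\c_j&a_j\end{smallmatrix}\right]$ be as above, with fundamental matrix $\Phi_j$. Suppose that $r_j\in X(I)$ solves $r_j'=-2a_jr_j+b_j-c_jr_j^2$, and that $r_1(0)=r_2(0)$. Put $\mu_j=a_j+c_jr_j$, and define $\theta$ and $\gamma$ by
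\begin{equation}\label{E:thga}
\theta'=\mu_1-\mu_2,\quad \gamma'=(\mu_1+\mu_2)\gamma+c_1e^{-\theta}-c_2e^\theta,\quad \theta(0)=\gamma(0)=0 .
\end{equation}
Then $P=\Phi_1\Phi_2^{-1}$ is given by
\begin{equation}\label{E:P}
P=\begin{bmatrix}e^{-\theta}+r_1\gamma&\ r_1e^\theta-r_2e^{-\theta}-r_1r_2\gamma\\ \gamma&e^\theta-r_2\gamma\end{bmatrix}.
\end{equation}
\end{lemma}

\begin{proof}
We have $P'=B_1P-PB_2$ and $P(0)=\Id$. Let $U_j=\left[\begin{smallmatrix}1&r_j\\0&1\end{smallmatrix}\right]$ and $\tilde P=U_1^{-1}PU_2$. The Riccati equations give $\tilde P'=L_1\tilde P-\tilde PL_2$, where $L_j=\left[\begin{smallmatrix}-\mu_j&0\\c_j&\mu_j\end{smallmatrix}\right]$. Since $\tilde P(0)=\Id$, we find $\tilde P=\left[\begin{smallmatrix}e^{-\theta}&0\\\gamma&e^\theta\end{smallmatrix}\right]$.
\end{proof}

Each matrix in \eqref{E:lax} satisfies $B(\bar z)=C\overline{B(z)}C^{-1}$ with $C=\left[\begin{smallmatrix}0&1\\\sigma&0\end{smallmatrix}\right]$. In both applications below we therefore have
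\begin{equation}\label{E:sym}
P_{12}(\bar z)=\sigma\overline{P_{21}(z)},\qquad P_{11}(\bar z)=\overline{P_{22}(z)} .
\end{equation}

\begin{proof}[Proof of Prop.~\ref{P:BM}]
Let $u_1$, $u_2$ be the two potentials. Take $B_j=B^x[u_j]$ on an arbitrary interval $[0,T]$ of the $x$-axis. Apply \eqref{E:Phi} with $\Lambda$ a large multiple of $1+|z|$. It shows that, for each $x$, $P$ is an entire function of $z$ of exponential type.

For $z\in\Sigma$, Lemma \ref{L:P} applies with $a_j=iz/2$ and $c_j=\sigma\bar u_j$. Lemma \ref{L:XY} and \eqref{E:rbound} give $\|\theta\|_Z\lesssim\ka^{-4\ep}$. Since $\R(iz)\le-\ka/4$, Lemmas \ref{L:Z} and \ref{L:ODE} give
$$\|\gamma\|_X\lesssim\eta_0^2\|\gamma\|_X+\ka^{-2\ep}.$$
Thus $P=\Id+O(\ka^{-2\ep})$ on $\Sigma$. By \eqref{E:sym}, the same holds on the reflection of $\Sigma$ in the real axis.

The two remaining sectors have opening $\pi/4$, so $P$ is bounded there by the Phragm\'en--Lindel\"of principle. Liouville's theorem gives $P\equiv\Id$. Since $P'=B_1P-PB_2$, we conclude that $u_1=u_2$ on $(0,T)$.
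\end{proof}

\begin{proof}[Proof of Prop.~\ref{P:neumann}]
In this proof $\Lambda=\ka^2$, and the spaces $X$, $Y$, $Z$ are taken with the smaller index $\beta=\ep/4$. The assumed bounds remain valid for these norms. Put $G=G_1-G_2$, $d=m_1-m_2$, and
\begin{gather*}
\Delta(z)=\|G\|_Y+\Lambda^{1/2}\|d(z)\|_{L^2(I)},\\
D^2=\|G\|_{H^{(\ep-1)/2}}^2+\sum_\pm\int_1^\infty\Lambda^\ep\|d(z_\pm)\|_{L^2(I)}^2\,d\Lambda .
\end{gather*}
By hypothesis (c), $D$ is finite. Our goal is to show that $D=0$. Since
$$\int_1^\infty\Lambda^{\ep/2-1}(\Lambda+|\tau|)^{\ep/2-1}\,d\Lambda\lesssim\la\tau\ra^{\ep-1},$$
we have
\begin{equation}\label{E:Delta}
\sum_\pm\int_1^\infty\Lambda^{\ep-1}\Delta(z_\pm)^2\,d\Lambda\lesssim D^2 .
\end{equation}

Let $B_j$ be the matrix $B^t$ with $(u,u_x)$ replaced by $(F,G_j)$. Lemma \ref{L:P} applies for $z\in\Sigma$, with $r_j=m_j$ and
$$a_j=-\tfrac p2+i\sigma|F|^2,\qquad c_j=\sigma(z\bar F-i\bar G_j),\qquad c_1-c_2=-i\sigma\bar G .$$
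Apply \eqref{E:Phi} with a large multiple of $1+|z|^2$ as the parameter. It shows that, for each $t$, $P(z,t)$ is entire in $z$ and of order at most $2$.

\emph{Step 1. Perturbative bounds.}
Let $z$ be as in hypothesis (b). As in \eqref{E:coef}, $\|c_j\|_Y\lesssim\eta$ and $\||F|^2\|_Y\lesssim\eta^2$. Also $\Delta\lesssim\eta$. Subtracting the equations for $m_1$ and $m_2$ gives $d(0)=0$ and
\begin{equation}\label{E:d}
\begin{aligned}
d'&=pd+iG+\cN_d,\\
\cN_d&=-2i\sigma|F|^2d-c_1(m_1+m_2)d-(c_1-c_2)m_2^2 .
\end{aligned}
\end{equation}
Here $\|\cN_d\|_Y\lesssim\eta^2(\|d\|_{X(I)}+\|G\|_Y)$. Moreover $\theta'=c_1d+(c_1-c_2)m_2$. Lemmas \ref{L:ODE} and \ref{L:XY}(c) therefore yield
\begin{equation}\label{E:dbound}
\|d\|_{X(I)}\lesssim\Delta,\qquad\|\cN_d\|_Y\lesssim\eta^2\Delta,\qquad\|\theta\|_Z\lesssim\eta\Delta .
\end{equation}

Suppose now that $\frac\pi8\le\arg z\le\frac\pi4$, so that $\R p\ge\Lambda/\sqrt2$. By \eqref{E:thga},
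\begin{equation}\label{E:gamma}
\begin{aligned}
\gamma'&=-p\gamma-i\sigma\bar G+\cN_\gamma,\\
\cN_\gamma&=(2i\sigma|F|^2+c_1m_1+c_2m_2)\gamma+c_1(e^{-\theta}-1)-c_2(e^\theta-1).
\end{aligned}
\end{equation}
By Lemma \ref{L:Z}, $\|\cN_\gamma\|_Y\lesssim\eta^2(\|\gamma\|_{X(I)}+\Delta)$. By \eqref{E:P},
$$P_{12}-d=m_1(e^\theta-1)-m_2(e^{-\theta}-1)-m_1m_2\gamma .$$
Using the second case of Lemma \ref{L:ODE}, we obtain
\begin{equation}\label{E:gbound}
\|\gamma\|_{X(I)}\lesssim\Delta,\qquad\|\cN_\gamma\|_Y+\|P_{12}-d\|_{X(I)}\lesssim\eta^2\Delta .
\end{equation}

\emph{Step 2. Two bounded holomorphic functions.}
By \eqref{E:gbound}, $P_{12}$ and $P_{21}=\gamma$ are bounded for $\frac\pi8\le\arg z\le\frac\pi4$. By \eqref{E:sym}, $P_{12}$ is also bounded for $-\frac\pi4\le\arg z\le-\frac\pi8$. The sector in between has opening $\pi/4$, and $P_{12}$ has order at most $2<4$. By the Phragm\'en--Lindel\"of principle, $P_{12}(\cdot,t)$ is bounded on the whole sector $|\arg z|\le\frac\pi4$.

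Consider the regions
$$S_+=\{|z|\ge1,\ \tfrac\pi4\le\arg z\le\tfrac{3\pi}4\},\qquad S_-=\{|z|\ge1,\ |\arg z|\le\tfrac\pi4\}.$$
The map $z\mapsto\zeta=p+1/p$ takes $S_+$ onto the closed upper half-plane and $S_-$ onto the closed lower half-plane. In each case it is a homeomorphism, conformal in the interior. Define
$$H_+(\zeta,t)=d(z,t)\quad(z\in S_+),\qquad H_-(\zeta,t)=P_{12}(z,t)\quad(z\in S_-).$$
For each $t$, these functions are bounded and holomorphic in their half-planes, and continuous up to the real axis.

\emph{Step 3. The jump across the real axis is small.}
At $\zeta=\Lambda+\Lambda^{-1}$, the jump $H_+-H_-$ equals $d(z_+)-P_{12}(z_+)$. This is estimated in \eqref{E:gbound}.

At $\zeta=-\Lambda-\Lambda^{-1}$, the jump equals
$$d(z_-)-P_{12}(\bar z_+)=d(z_-)-\sigma\overline{\gamma(z_+)} .$$
By \eqref{E:d} and \eqref{E:gamma}, both terms on the right vanish at $t=0$ and solve an equation of the form $h'=-\Lambda h+iG+\cdots$. So $G$ cancels, and on $I$ the jump is
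$$(\partial_t+\Lambda)^{-1}\big(\cN_d(z_-)-\sigma\overline{\cN_\gamma(z_+)}\big).$$
In both cases we conclude that
\begin{equation}\label{E:jump}
\|H_+-H_-\|_{L^2(I)}\lesssim\eta^2\Lambda^{-1/2}\big(\Delta(z_+)+\Delta(z_-)\big).
\end{equation}

We use \eqref{E:jump} for $\ka\ge2$, where $|\zeta|\sim\Lambda$ and $|d\zeta|\sim d\Lambda$. The rest of the real axis is a bounded interval, corresponding to points with $1\le\ka\le2$. For these, \eqref{E:dbound} gives $\|d\|_{L^\infty(I)}\lesssim D+T^{1/2}\|d\|_{L^\infty(I)}$, so $|d|\lesssim D$. Also $(\Phi_1^{-1}\Phi_2)'=\Phi_1^{-1}(B_2-B_1)\Phi_2$, so \eqref{E:Phi} gives $|P-\Id|\lesssim\|G\|_Y\lesssim D$. Thus
\begin{equation}\label{E:low}
\|d\|_{L^2(I)}+\|P_{12}\|_{L^2(I)}\lesssim T^{1/2}D\qquad(z\in S_\pm\text{ respectively, }\ka\le2).
\end{equation}
Combining \eqref{E:Delta}, \eqref{E:jump} and \eqref{E:low} with $T\le\eta$, we get
\begin{equation}\label{E:jump2}
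\int_\RR\la\zeta\ra^\ep\|H_+-H_-\|_{L^2(I)}^2\,d\zeta\lesssim\eta D^2 .
\end{equation}

\emph{Step 4. Conclusion.}
The boundary values of $H_+$ belong to $L^2(\RR\times I)$, because $D<\infty$. By \eqref{E:jump2}, so do those of $H_-$. A bounded holomorphic function on a half-plane with $L^2$ boundary values belongs to the Hardy space $H^2$ \cite[Ch.~II]{Ga}. So, for almost every $t$, $H_+(\cdot,t)$ is the Riesz projection of $(H_+-H_-)(\cdot,t)$.

The Riesz projection is bounded on $L^2(\la\zeta\ra^\ep d\zeta)$, since $\la\zeta\ra^\ep$ is an $A_2$ weight \cite{HMW73}. Integrating in $t$, and using \eqref{E:jump2} and \eqref{E:low}, we obtain
\begin{equation}\label{E:dfinal}
\sum_\pm\int_1^\infty\Lambda^\ep\|d(z_\pm)\|_{L^2(I)}^2\,d\Lambda\lesssim\eta D^2 .
\end{equation}

It remains to recover $G$. The function $(\partial_t+\Lambda)^{-1}G$ vanishes for $t<0$. On $I$, by \eqref{E:d},
$$i(\partial_t+\Lambda)^{-1}G=d(z_-)-(\partial_t+\Lambda)^{-1}\cN_d(z_-).$$
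Apply Lemma \ref{L:square}(a) to $G(T-\cdot)$, with $\ep/2$ in place of $\beta$. Together with \eqref{E:Delta}, \eqref{E:dbound} and \eqref{E:dfinal}, it gives
$$\|G\|_{H^{(\ep-1)/2}}^2\lesssim\int_1^\infty\Lambda^\ep\|(\partial_t+\Lambda)^{-1}G\|_{L^2(I)}^2\,d\Lambda\lesssim\eta D^2 .$$
Hence $D^2\lesssim\eta D^2$, and $D=0$ if $\eta$ is small. Thus $G=0$, and $d$ vanishes on the rays $z_\pm$. By analyticity, $d=0$ on $\Sigma\times I$.
\end{proof}

\end{document}
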